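\documentclass[11pt,letterpaper]{article}

\usepackage[numbers]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\E}{E}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\join}{\mathsf{join}}
\newcommand{\edit}{\mathsf{edit}}
\newcommand{\dropc}{\mathsf{drop}}
\newcommand{\copyc}{\mathsf{copy}}
\newcommand{\pgraph}[1]{\paragraph{#1.}}

\begin{document}

\title{Communication Is the Only Barrier to Near-Optimal Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A mechanism is called simple if its bids have polynomial length, so that agents must compress their valuations. Roughgarden showed that the approximate Nash equilibria of such a mechanism cannot guarantee a better approximation to the optimal welfare than a nondeterministic protocol with polynomial communication. We prove the converse for every convex class of valuations and every finite outcome space. Up to an arbitrarily small error, the best Price of Anarchy of a simple mechanism equals the best ratio of a nondeterministic protocol, and both equal the best ratio of a deterministic protocol. Our mechanism has voluntary participation and makes no positive transfers. Its guarantee holds under complete information for all approximate correlated equilibria, and for learning outcomes after polynomially many rounds. Among the consequences are a Price of Anarchy of $e/(e-1)$ for combinatorial public projects with submodular valuations, and the optimal Price of Anarchy for auctions with any fixed number of XOS bidders.
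\end{abstract}

\section{Introduction}

Many problems in mechanism design have exponentially many outcomes, and an agent cannot be asked to report a value for each of them. A common response is to let agents choose from a space of short bids and to measure the resulting loss by the \emph{Price of Anarchy}, which compares the optimal welfare with the welfare of the worst equilibrium. D\"utting, Henzinger, and Starnberger \cite{DHS13} call such a restriction a \emph{valuation compression}. They bound its cost for the VCG mechanism by adding up, over all agents, the gains from deviations that are available in the compressed space. They also show that a richer bidding space can make the worst equilibrium worse. This raises the question of how small the loss can be if the bidding space and the mechanism are designed together.

The general lower bound is due to Roughgarden \cite{Rou14}. Suppose that certifying an upper bound on the optimal welfare to within a factor $\alpha$ takes exponential communication. Then no mechanism with short bids has a Price of Anarchy below $\alpha$ with respect to approximate Nash equilibria. For subadditive bidders this barrier is $2$, and simultaneous first-price auctions meet it \cite{FFGL13}.

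For other classes the known formats and the barrier are apart. For submodular bidders, simultaneous first-price auctions have a Price of Anarchy of exactly $e/(e-1)$ \cite{ST13,CKST16}, protocols do better \cite{FV10}, and the published lower bound is $2e/(2e-1)$ \cite{DV13}. Roughgarden, Syrgkanis, and Tardos \cite[Section~9.1]{RST17} ask for the best Price of Anarchy of a simple auction in this case. For public projects with submodular valuations the greedy algorithm has ratio $e/(e-1)$, while the loss of item bidding at pure Nash equilibria grows linearly with the number of agents \cite{LSST13}. Behind these gaps lies one question: is communication the only obstacle to good equilibria, or do incentives impose a further one?

\pgraph{Our Contribution}
We show that communication is the only obstacle whenever the class of valuations is convex. This covers submodular, XOS, and subadditive valuations, as well as classes with complements, and it is not specific to auctions. Our main result, Theorem~\ref{thm:main}, states that for every ratio $\alpha$ the following are equivalent, up to an arbitrarily small error:
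\begin{itemize}
\item a deterministic protocol finds an $\alpha$-approximation with polynomial communication;
\item upper bounds on the optimal welfare have short certificates to within a factor $\alpha$;
\item some simple mechanism has Price of Anarchy $\alpha$ for approximate correlated equilibria;
\item some simple mechanism has Price of Anarchy $\alpha$ for approximate Nash equilibria.
\end{itemize}
The implication from the last statement to the second is Roughgarden's theorem. Our contribution is that the second implies the first and the third. Every deterministic protocol can therefore be turned into a simple mechanism with the same ratio. Conversely, a lower bound for deterministic protocols already bounds the Price of Anarchy of all simple mechanisms.

The proof designs a valuation compression around the certificates. We first turn the certificates into linear \emph{tests} on lotteries, and show that lotteries which pass all tests can be rounded without knowing the valuations. Each agent then bids a short \emph{trial list} of outcomes. The list is used with a tiny probability, and the agent pays a toll that grows when tests are violated. Adding up deviations, as in \cite{DHS13}, shows that the trial lists nearly solve the relaxation defined by the tests. Rounding these lists directly would give the agents a much stronger reason to distort them. We therefore round a second list, the agent's \emph{claim}, and check it against another agent's \emph{forecast} of the trial list.

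Table~\ref{tab:summary} lists some consequences. For submodular public projects we obtain a Price of Anarchy of $e/(e-1)$. We know of no earlier constant bound for this problem. For auctions with $n$ XOS bidders we determine the optimal Price of Anarchy for every $n$. For MPH-$k$ valuations we improve the bound of $2k$ from \cite{FFIILS15} to $k+1$. For submodular bidders we show that the number asked for in \cite{RST17} is exactly the best ratio achievable with polynomial communication. We do not determine its numerical value.

Our mechanism is simple in the formal sense of \cite{Rou14}. It is not a practical proposal, and we do not bound the time needed to compute its outcome. Our results concern complete information. In contrast to the relaxed smoothness of \cite{DHS13}, our deviations depend on the agent's own bid, so our bounds do not extend to coarse correlated equilibria. It remains open whether there are similar characterizations for coarse correlated equilibria, for Bayes-Nash equilibria, and for non-convex classes such as gross substitutes.

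\begin{table}[t]
\centering
\caption{\small Price of Anarchy of simple mechanisms, up to an arbitrarily small error. New bounds are in bold.}
\label{tab:summary}
\smallskip
\begin{tabular}{lll}
\hline
problem & earlier & this paper\\
\hline
any convex class & at least the certificate ratio & \textbf{equal to it}\\
public projects, submodular & linear in $n$ for item bidding & $\boldsymbol{e/(e-1)}$\\
auctions, $n$ XOS bidders & $e/(e-1)$ & $\boldsymbol{1/(1-(1-1/n)^n)}$, \textbf{optimal}\\
auctions, MPH-$k$ & $2k$ & $\boldsymbol{k+1}$\\
\hline
\end{tabular}
\end{table}

\pgraph{Related Work}
Smoothness arguments for mechanisms, including deviations that depend on the agent's own bid, are developed in \cite{ST13}. Reductions from algorithms to mechanisms with a small Price of Anarchy are known for greedy algorithms \cite{LB10} and for relax-and-round algorithms \cite{DKT15}. They are tied to these forms of algorithm and in general lose a further factor.

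Several of our tools have precedents. Letting one agent's message set the terms for another goes back to Hurwicz \cite{Hur79} and Walker \cite{Wal81}. Eliciting preferences with small-probability lotteries is central to virtual implementation \cite{AM92}, where agents report entire preference profiles. Segal \cite{Seg10} relates the message length of pure Nash implementation to the cost of verification. The efficiency of correlated equilibria in smooth concave potential games is due to Neyman \cite{Ney97}, and exponential penalties for linear constraints are standard \cite{PST95}. The minimax argument for oblivious rounding appears in \cite{FFT16}.

\section{Preliminaries}\label{sec:prelim}

\pgraph{Welfare Problems}
A \emph{welfare problem} has a set $N$ of $n$ agents and a finite set $O$ of at least two outcomes, one of which is the \emph{null outcome} $\emptyset$. Let $d=\lceil\log_2|O|\rceil$. Agent $i$ has a valuation $v_i:O\to[0,1]$ with $v_i(\emptyset)=0$ from a class $V_i$, and we write $V=\prod_i V_i$. For a lottery $x$ over outcomes, $v_i(x)$ denotes the expected value. The \emph{welfare} of $x$ is $\SW(x)=\sum_i v_i(x)$, and $\OPT(v)=\max_{o\in O}\sum_i v_i(o)$. The problem is \emph{convex} if every $V_i$ is convex and contains the zero function.

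In a \emph{combinatorial auction} an outcome assigns disjoint bundles of $m$ items to the agents, and $v_i$ is a monotone function of the bundle of agent $i$. In a \emph{public project} an outcome is a set of at most $k$ out of $m$ items, and $v_i$ is a monotone function of this set. In both cases $d$ is polynomial in $n$ and $m$, and the null outcome uses no items.

A set function is \emph{MPH-$k$} if it is a maximum of functions of the form $S\mapsto\sum_{A\subseteq S,\,1\le|A|\le k}a_A$ with all $a_A\ge0$. The case $k=1$ is \emph{XOS}. Submodular and subadditive functions are defined by linear inequalities, so these classes are convex. The class MPH-$k$ is convex because a sum of maxima is a maximum of sums.

\pgraph{Simple Mechanisms}
A \emph{mechanism} gives each agent a finite set $B_i$ of bids. It maps a profile $b$ to a lottery $f(b)$ over outcomes and to payments $p_i(b)$. The utility of agent $i$ is $u_i(b)=v_i(f(b))-p_i(b)$.

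All our statements are about families of problems and an accuracy $\epsilon\in(0,1]$. \emph{Polynomial} means bounded by a fixed polynomial in $n$, $d$, and $1/\epsilon$. Following \cite{Rou14}, a mechanism is \emph{simple} if $\log|B_i|$ and $|p_i(b)|$ are polynomial. It is \emph{voluntary} if all payments are non-negative and every agent has a bid with which he pays nothing, whatever the others bid.

\pgraph{Solution Concepts}
A \emph{deviation} of agent $i$ is a map $\phi:B_i\to B_i$. Its \emph{gain} under a distribution $\cB$ over bid profiles is
\[
\E_{b\sim\cB}\bigl[u_i(\phi(b_i),b_{-i})-u_i(b)\bigr].
\]
The distribution is a \emph{$\zeta$-correlated equilibrium ($\zeta$-CE)} if no deviation gains more than $\zeta$. It is a \emph{$\zeta$-mixed Nash equilibrium ($\zeta$-MNE)} if in addition the bids are independent. Exact equilibria are included in both notions. We place no restriction, such as conservative bidding, on the agents.

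\pgraph{Price of Anarchy}
A lottery $x$ is an \emph{$(\alpha,\epsilon)$-approximation} if $\SW(x)\ge\OPT(v)/\alpha-\epsilon$. We apply the same term to a distribution over bids through the lottery that it induces. If all non-zero values are at least $1/H$, then $\OPT(v)$ is zero or at least $1/H$, and the additive error becomes a multiplicative one. So for polynomially bounded integer valuations, rescaled to $[0,1]$, our bounds are bounds on the Price of Anarchy in the usual sense.

\pgraph{Protocols and Certificates}
In a deterministic \emph{protocol} the agents take turns writing bits on a blackboard, and the transcript determines the outcome. We describe nondeterministic protocols by their rectangles. A \emph{system of $(\alpha,\delta)$-certificates} is a finite family $\cR$ of non-empty product sets $R=R_1\times\dots\times R_n\subseteq V$ such that every $v\in V$ lies in some $R\in\cR$ with
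\[
\OPT(v')\le\alpha\cdot\OPT(v)+\delta\qquad\text{for all } v'\in R.
\]
Its \emph{length} is $\log_2|\cR|$. A prover names $R$, agent $i$ checks that $v_i\in R_i$, and the agents conclude that the optimal welfare is at most $\sup_{v'\in R}\OPT(v')$.

\section{Relaxations and Oblivious Rounding}\label{sec:relax}

We first replace certificates by linear constraints. The relaxed problem gives every agent a lottery of his own, and the constraints limit how incompatible these lotteries can be. Throughout, $\alpha\ge1$ and $\delta\ge0$.

\begin{definition}\label{def:relax}
A \emph{test} is a tuple $t=(t_1,\dots,t_n)$ of functions $t_i:O\to[0,1]$ with $t_i(\emptyset)=0$. Let $\cT$ be a non-empty finite set of tests. The \emph{excess} of a profile $x=(x_1,\dots,x_n)$ of lotteries is
\[
\eta(x)=\max\Bigl\{0,\ \max_{t\in\cT}\Bigl(\sum_i t_i(x_i)-\OPT(t)\Bigr)\Bigr\}.
\]
The set $\cT$ is an \emph{$(\alpha,\delta)$-relaxation} if for all $v\in V$ and all profiles $x$,
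\[
\sum_i v_i(x_i)\le\alpha\cdot\OPT(v)+\delta+n\cdot\eta(x).
\]
\end{definition}

Tests need not belong to $V$. If all agents have the same lottery, the excess is zero.

\begin{lemma}\label{lem:tests}
If $\cR$ is a system of $(\alpha,\delta)$-certificates, then there is an $(\alpha,\delta)$-relaxation $\cT$ with $|\cT|\le|\cR|$.
\end{lemma}
\begin{proof}
For $R\in\cR$ define the test $t^R$ by $t^R_i(o)=\sup_{v_i\in R_i}v_i(o)$. Since $R$ is a product set, the suprema for a fixed outcome can be taken separately for each agent. Hence $\OPT(t^R)=\sup_{v'\in R}\OPT(v')$. Given $v$, let $R\ni v$ be its certificate. Then for every $x$,
\[
\sum_i v_i(x_i)\le\sum_i t^R_i(x_i)\le\OPT(t^R)+\eta(x)\le\alpha\cdot\OPT(v)+\delta+\eta(x).\qedhere
\]
\end{proof}

The next lemma is the only place where convexity is used. It merges the agents' lotteries into a single one that does not depend on the valuations.

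\begin{lemma}\label{lem:round}
Suppose that the problem is convex and that $\cT$ is an $(\alpha,\delta)$-relaxation. Then for every profile $x$ of lotteries there is a lottery $\rho(x)$ such that for every agent $i$ and every $v_i\in V_i$,
\[
v_i(\rho(x))\ge\frac{v_i(x_i)}{\alpha}-\delta-n\cdot\eta(x).
\]
\end{lemma}
\begin{proof}
Consider the function $F(\rho,v)=\alpha\sum_i v_i(\rho)-\sum_i v_i(x_i)$, where $\rho$ is a lottery and $v$ lies in the closure of $V$. It is bilinear, and both domains are compact and convex. By Definition~\ref{def:relax} and continuity, $\max_\rho F(\rho,v)\ge-\delta-n\eta(x)$ for every $v$. By the minimax theorem, a single lottery $\rho(x)$ satisfies this bound for all $v$. Apply it to the profile in which agent $i$ has valuation $v_i$ and all other valuations are zero, and divide by $\alpha\ge1$.
\end{proof}

\section{A Mechanism with Compressed Bids}\label{sec:mechanism}

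Fix a convex problem, an $(\alpha,\delta)$-relaxation $\cT$, and $\epsilon\in(0,1]$. Let $h=\ln((2n+2)|\cT|)$. The mechanism uses the following parameters, each defined in terms of the earlier ones:
\begin{equation}\label{eq:params}
\theta=\frac{\epsilon}{15n^3},\quad
\Gamma=\frac{2n}{\theta^3},\quad
\lambda=\frac{\Gamma h}{\theta},\quad
L=\Bigl\lceil\frac{2n\Gamma\lambda}{\theta}\Bigr\rceil,\quad
\sigma=\frac{\theta^2}{(n+1)\Gamma},\quad
\zeta=\frac{\sigma\theta}{nL}.
\end{equation}
These numbers and their inverses are bounded by polynomials in $n$, $h$, and $1/\epsilon$. Note that $\zeta\le\sigma\le\theta^2$.

\pgraph{Bids}
A \emph{list} is an $L$-tuple of outcomes, which we also read as the lottery that picks a uniformly random entry. The \emph{null list} has all entries equal to $\emptyset$. An agent $i$ either \emph{abstains}, or \emph{participates} and submits
\begin{itemize}
\item an outcome $w_i$, his \emph{wish};
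\item a list $x_i$, his \emph{trial list};
\item a list $c_i$, his \emph{claim};
\item for every $k\in N$ a list $y_{ik}$, his \emph{forecast} of the trial list of agent $k$.
\end{itemize}
Let $K$ be the set of participants. For $i\notin K$ we let $x_i$ and $c_i$ be null. The \emph{auditor} $\kappa(k)$ of a participant $k$ is the next participant in cyclic order. Thus $\kappa(k)\ne k$ unless $|K|=1$. Only the auditors' forecasts are used, and we abbreviate $y_k=y_{\kappa(k),k}$.

\pgraph{Outcome}
For each participant $i$, the mechanism chooses $w_i$ with probability $\theta$ and draws from $x_i$ with probability $\sigma$. With probability $1-n(\theta+\sigma)$ it draws from the lottery $\rho(c)$ of Lemma~\ref{lem:round}. With the remaining probability $(n-|K|)(\theta+\sigma)$ it chooses $\emptyset$.

\pgraph{Payments}
For a given set $K$, the \emph{gaps} are the following functions of the trial lists and forecasts:
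\[
0,\qquad
\sum_{k\in K}t_k(x_k)-\OPT(t)\quad(t\in\cT),\qquad
\pm\bigl(t_k(x_k)-t_k(y_k)\bigr)\quad(t\in\cT,\ k\in K).
\]
There are at most $1+(2n+1)|\cT|\le e^h$ of them, and each is at most $n$. Define their maximum and their soft maximum by
\[
G(b)=\max_g g(b),\qquad \Psi(b)=\frac1\lambda\ln\sum_g e^{\lambda g(b)}.
\]
Then $0\le\eta(x)\le G(b)\le\Psi(b)\le G(b)+h/\lambda\le n+1$.

An agent who abstains pays nothing. Every participant $i$ pays the \emph{toll} $\sigma\Gamma\,\Psi(b)$, which lies in $[0,\theta^2]$. In addition he pays a \emph{fine} of $1/\theta$ if $|K|\ge2$ and
\[
t_i(c_i)>t_i(y_i)+\theta\qquad\text{for some } t\in\cT.
\]
A null claim is never fined.

The mechanism is voluntary, its payments are at most $2/\theta$, and its bids have $O(nLd)$ bits. So it is simple whenever $\log|\cT|$ is polynomial.

\section{Upper Bounds for CE and Regret Minimization}\label{sec:upper}

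Our analysis of the mechanism uses four kinds of deviation. The first changes the bid only if the agent abstains, and the other three only if he participates.
\begin{itemize}
\item $\join_o$: participate with wish $o$ and with all lists null.
\item $\edit_{r,o}$: overwrite entry $r$ of the trial list and of all forecasts with the outcome $o$.
\item $\dropc$: replace the claim with the null list.
\item $\copyc$: replace the claim with the trial list.
\end{itemize}
We call a distribution over bid profiles \emph{stable} if none of these deviations gains more than $\zeta$ for any agent.

\begin{proposition}\label{prop:stable}
Suppose that the problem is convex, that $\cT$ is an $(\alpha,\delta)$-relaxation, and that the mechanism of Section~\ref{sec:mechanism} is used. Then for every $v\in V$, every stable distribution is an $(\alpha,n\delta+\epsilon)$-approximation.
\end{proposition}

The proof rests on three lemmata. The first is a smoothness inequality for the trial lists. The second shows that stable trial lists are valuable and nearly pass all tests. The third shows that each agent can secure a $1/\alpha$ fraction of the value of his trial list. Fix $v\in V$ and an optimal outcome $o^*$.

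\begin{lemma}\label{lem:smooth}
For every bid profile $b$ with participants $K$,
\[
\frac1\sigma\sum_{i\in K}\sum_{r=1}^{L}\bigl[u_i(\edit_{r,o^*}(b_i),b_{-i})-u_i(b)\bigr]
\ \ge\ \sum_{i\in K}\bigl[v_i(o^*)-v_i(x_i)\bigr]+\Gamma\,G(b)-2\theta.
\]
\end{lemma}
\begin{proof}
An edit by a participant $i$ changes neither $K$, nor the wishes, nor the claims. It also does not change whether $i$ is fined: if $|K|\ge2$, then $y_i$ is submitted by another agent, and if $|K|=1$ there are no fines. So if an edit by $i$ turns $b$ into $b'$ and $x_i$ into $x'_i$, then
\begin{equation}\label{eq:gain}
u_i(b')-u_i(b)=\sigma\bigl[v_i(x'_i)-v_i(x_i)\bigr]-\sigma\Gamma\bigl[\Psi(b')-\Psi(b)\bigr].
\end{equation}

Let $b^{i,r}$ be the profile after $i$ applies $\edit_{r,o^*}$. Overwriting entry $z(r)$ of a list $z$ changes the expectation of a function $a:O\to[0,1]$ by $(a(o^*)-a(z(r)))/L$. This is at most $1/L$ in absolute value, and its sum over $r$ is $a(o^*)-a(z)$. In particular, the terms $v_i(x'_i)-v_i(x_i)$ in \eqref{eq:gain} sum over $r$ to $v_i(o^*)-v_i(x_i)$. It therefore remains to show that
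\begin{equation}\label{eq:psi}
\Gamma\sum_{i\in K}\sum_{r=1}^L\bigl[\Psi(b^{i,r})-\Psi(b)\bigr]\le-\Gamma\,G(b)+2\theta.
\end{equation}

For a gap $g$ let $\Delta^{i,r}_g=g(b^{i,r})-g(b)$. Then $|\Delta^{i,r}_g|\le2/L$. The weights $q_g=e^{\lambda(g(b)-\Psi(b))}$ form a probability distribution over the gaps. By Hoeffding's lemma,
\begin{equation}\label{eq:hoeffding}
\Psi(b^{i,r})-\Psi(b)=\frac1\lambda\ln\sum_g q_g\,e^{\lambda\Delta^{i,r}_g}
\le\sum_g q_g\,\Delta^{i,r}_g+\frac{2\lambda}{L^2}.
\end{equation}

Let $b^*$ be obtained from $b$ by setting all entries of all participants' trial lists and forecasts to $o^*$. Every gap is a constant plus a sum of terms that each depend on one list, and every list is submitted by exactly one participant. Hence
\[
\sum_{i\in K}\sum_{r=1}^L\Delta^{i,r}_g=g(b^*)-g(b).
\]
Moreover $g(b^*)\le0$ for every gap. Indeed, in $b^*$ all forecasts are exact, and $\sum_{k\in K}t_k(o^*)\le\OPT(t)$ because tests are non-negative.

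Finally, $g(b)=\Psi(b)+(\ln q_g)/\lambda$, and the entropy of $q$ is at most $h$. So $\sum_g q_g\,g(b)\ge G(b)-h/\lambda$. Summing \eqref{eq:hoeffding} over $i$ and $r$ now gives
\[
\sum_{i\in K}\sum_{r=1}^L\bigl[\Psi(b^{i,r})-\Psi(b)\bigr]\le-G(b)+\frac h\lambda+\frac{2n\lambda}{L}.
\]
By \eqref{eq:params} we have $\Gamma h/\lambda=\theta$ and $2n\Gamma\lambda/L\le\theta$, which proves \eqref{eq:psi}.
\end{proof}

\begin{lemma}\label{lem:trial}
Under every stable distribution,
\[
\E\Bigl[\sum_{i\in N}v_i(x_i)\Bigr]\ge\OPT(v)-5n\theta
\qquad\text{and}\qquad
\Pr[G(b)>\theta]\le\theta^2.
\]
\end{lemma}
\begin{proof}
Take expectations in Lemma~\ref{lem:smooth}. Edits do not affect agents who abstain, so the left-hand side becomes $1/\sigma$ times the sum of the gains of $nL$ deviations. This is at most $nL\zeta/\sigma=\theta$. Thus
\begin{equation}\label{eq:trial}
\E\Bigl[\sum_{i\in N}v_i(x_i)\Bigr]\ \ge\ \E\Bigl[\sum_{i\in K}v_i(o^*)\Bigr]+\Gamma\,\E[G(b)]-3\theta.
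\end{equation}
The left-hand side is at most $n$. Hence $\E[G(b)]\le(n+3\theta)/\Gamma\le\theta^3$, and Markov's inequality gives the second claim.

For the first claim consider the deviation $\join_{o^*}$ of agent $i$. When $i$ abstains, it moves probability $\theta$ from $\emptyset$ to $o^*$. The rest of the lottery is unchanged, because the trial list and the claim of $i$ remain null. The agent pays a toll of at most $\theta^2$ and no fine. Stability therefore gives
\[
\Pr[i\notin K]\cdot\theta\,v_i(o^*)-\theta^2\le\zeta\le\theta^2,
\]
and so $\Pr[i\notin K]\cdot v_i(o^*)\le2\theta$. It follows that $\E[\sum_{i\in K}v_i(o^*)]\ge\OPT(v)-2n\theta$. Substituting this into \eqref{eq:trial} and using $G(b)\ge0$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:claim}
Under every stable distribution, every agent $i$ has
\[
\E[u_i(b)]\ge\frac{\E[v_i(x_i)]}{\alpha}-\delta-10n^2\theta.
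\]
\end{lemma}
\begin{proof}
We first show that fines are rare. With the deviation $\dropc$, an agent $k$ avoids the fine, pays the same toll, and loses at most $1$ in value. Hence $\Pr[k\text{ is fined}]/\theta-1\le\zeta$, and $k$ is fined with probability at most $2\theta$. Call a profile $b$ \emph{bad} if $G(b)>\theta$ or some agent is fined. By Lemma~\ref{lem:trial}, $b$ is bad with probability at most $\theta^2+2n\theta\le3n\theta$.

Now let agent $i$ apply $\copyc$, and let $c'=(x_i,c_{-i})$ be the resulting profile of claims. Suppose that $b$ is not bad and that $i\in K$. If $k\ne i$ is another participant, then $|K|\ge2$ and $k$ is not fined. So for every test $t$,
\[
t_k(c_k)\le t_k(y_k)+\theta\le t_k(x_k)+2\theta.
\]
Together with $\eta(x)\le G(b)\le\theta$ this gives $\eta(c')\le2n\theta$. The lottery $\rho(c')$ is used with probability at least $1-2n\theta$, and values lie in $[0,1]$. By Lemma~\ref{lem:round}, the value of agent $i$ after the deviation is at least
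\[
v_i(\rho(c'))-2n\theta\ \ge\ \frac{v_i(x_i)}{\alpha}-\delta-2n^2\theta-2n\theta.
\]
The same bound holds if $i\notin K$, because then $v_i(x_i)=0$. If $b$ is bad, the value is at least $0\ge v_i(x_i)/\alpha-1$. So the expected value after the deviation is at least
\[
\frac{\E[v_i(x_i)]}{\alpha}-\delta-2n^2\theta-5n\theta.
\]

After the deviation, agent $i$ is fined only if $t_i(x_i)>t_i(y_i)+\theta$ for some test, which requires $G(b)>\theta$. By Lemma~\ref{lem:trial} his expected fine is at most $\theta^2/\theta=\theta$. His toll is at most $\theta^2\le\theta$. The deviation gains at most $\zeta\le\theta$, so
\[
\E[u_i(b)]\ge\frac{\E[v_i(x_i)]}{\alpha}-\delta-(2n^2+5n+3)\theta.
\]
The claim follows because $2n^2+5n+3\le10n^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Payments are non-negative, so the welfare is at least the sum of the utilities. By Lemmata~\ref{lem:claim} and~\ref{lem:trial}, the expected welfare is at least
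\[
\frac{\OPT(v)-5n\theta}{\alpha}-n\delta-10n^3\theta
\ \ge\ \frac{\OPT(v)}{\alpha}-n\delta-15n^3\theta,
\]
and $15n^3\theta=\epsilon$.
\end{proof}

Every $\zeta$-CE is stable. So is the empirical distribution of a sequence of bid profiles in which each agent has average regret at most $\zeta$ with respect to the four kinds of deviation. This proves the following.

\begin{theorem}\label{thm:ce}
Suppose that the problem is convex and has an $(\alpha,\delta)$-relaxation $\cT$ with $\log|\cT|$ polynomial. Then there are a simple voluntary mechanism and an inverse polynomial $\zeta$ such that for every $v\in V$:
\begin{enumerate}
\item every $\zeta$-CE is an $(\alpha,n\delta+\epsilon)$-approximation;
\item every sequence of bid profiles with average regret at most $\zeta$ with respect to the deviations $\join$, $\edit$, $\dropc$, and $\copyc$ has average welfare at least $\OPT(v)/\alpha-n\delta-\epsilon$.
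\end{enumerate}
\end{theorem}

The second part applies after polynomially many rounds. With full feedback and payoffs in $[0,1]$, a learner can achieve regret $O(\sqrt{T\log D})$ in $T$ rounds against any $D$ given deviations \cite{BM07}. Here $D\le(L+1)2^d+2$, and the range of the utilities is polynomial.

\section{Equivalence of Equilibria and Communication}\label{sec:equivalence}

We can now state our main result. The assumption $\alpha\le n$ in it is harmless, because the best outcome for the agent with the highest value is an $n$-approximation.

\begin{theorem}\label{thm:main}
Consider a family of convex welfare problems, each with a ratio $\alpha\in[1,n]$. The following statements, each required for all problems in the family and all $\epsilon\in(0,1]$, are equivalent.
\begin{enumerate}
\item[(a)] A deterministic protocol with polynomial communication finds an $(\alpha,\epsilon)$-approximation for every $v\in V$.
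\item[(b)] There is a system of $(\alpha,\epsilon)$-certificates of polynomial length.
\item[(c)] There are a simple voluntary mechanism and an inverse polynomial $\zeta$ such that, for every $v\in V$, every $\zeta$-CE is an $(\alpha,\epsilon)$-approximation.
\item[(d)] There are a simple mechanism and an inverse polynomial $\zeta$ such that, for every $v\in V$, every $\zeta$-MNE is an $(\alpha,\epsilon)$-approximation.
\end{enumerate}
\end{theorem}

The missing ingredient is a protocol. We obtain it by letting the agents edit their bids in our mechanism until nobody wants to continue.

\begin{lemma}\label{lem:protocol}
Suppose that the problem is convex and has an $(\alpha,\delta)$-relaxation $\cT$ with $\log|\cT|$ polynomial. Then a deterministic protocol with polynomial communication finds an $(\alpha,n\delta+2\epsilon)$-approximation.
\end{lemma}
\begin{proof}
Start from the profile in which all agents participate with wish $\emptyset$ and null lists. As long as some agent can raise his utility by more than $\zeta$ with an edit, the first such agent announces one, and it is applied. A step takes $O(n+d+\log L)$ bits. By \eqref{eq:gain} it raises the potential
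\[
\sum_i v_i(x_i)-\Gamma\,\Psi(b)
\]
by more than $\zeta/\sigma$. The potential lies in $[-(n+1)\Gamma,\,n]$, so the number of steps is polynomial.

At the end, the left-hand side in Lemma~\ref{lem:smooth} is at most $nL\zeta/\sigma=\theta$. Since $K=N$,
\[
\sum_i v_i(x_i)\ge\OPT(v)+\Gamma\,G(b)-3\theta.
\]
It follows that $\sum_i v_i(x_i)\ge\OPT(v)-3\theta$ and $\eta(x)\le G(b)\le\theta^3$. Summing Lemma~\ref{lem:round} over the agents gives
\[
\SW(\rho(x))\ge\frac{\OPT(v)}{\alpha}-3\theta-n\delta-n^2\theta^3\ge\frac{\OPT(v)}{\alpha}-n\delta-\epsilon.
\]

All agents know $\rho(x)$, and it remains to select one outcome from its support. Split the support into two parts whose sizes differ by at most one. Every agent announces his conditional expected value for each part to within $\epsilon/(2nd)$. We condition the lottery on the part with the larger announced total. This lowers the expected welfare by at most $\epsilon/d$. After at most $d$ repetitions a single outcome remains.
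\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (b). By Lemma~\ref{lem:tests} there is an $(\alpha,\epsilon/(2n))$-relaxation $\cT$ with $\log|\cT|$ polynomial. Theorem~\ref{thm:ce} with accuracy $\epsilon/2$ gives (c), and Lemma~\ref{lem:protocol} with accuracy $\epsilon/4$ gives (a). Clearly (c) implies (d). That (d) implies (b) is Roughgarden's theorem \cite{Rou14}. We repeat its proof in our notation in Appendix~\ref{app:barrier}.

It remains to show that (a) implies (b). Run the protocol with accuracy $\gamma=\epsilon/(2n)$, and let $o$ be its outcome. Then let every agent announce $v_i(o)$, rounded down to a multiple of $\gamma/n$. The profiles that produce a given transcript form a product set. If $v$ and $v'$ produce the same transcript, then
\[
\OPT(v')\le\alpha\Bigl(\sum_i v'_i(o)+\gamma\Bigr)\le\alpha\Bigl(\sum_i v_i(o)+2\gamma\Bigr)\le\alpha\cdot\OPT(v)+\epsilon.
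\]
So these product sets are certificates of polynomial length.
\end{proof}

\section{Bounds for Public Projects and Combinatorial Auctions}\label{sec:applications}

We close with consequences for specific problems. Say that a family of problems \emph{has equilibrium ratio $\alpha$} if statement (c) of Theorem~\ref{thm:main} holds for it. Our first application is to public projects. Here deterministic truthful mechanisms need exponential communication to reach a ratio of $m^{1/2-\gamma}$ for any constant $\gamma>0$ \cite{PSS08}.

\begin{theorem}\label{thm:cpp}
Public projects with monotone submodular valuations have equilibrium ratio $e/(e-1)$.
\end{theorem}
\begin{proof}
Run the greedy algorithm as a protocol. In each of $k$ rounds, every agent announces his marginal value for every item to within $\epsilon/(2nk)$, and the item with the largest announced total is added. The welfare is monotone and submodular, and each round falls short of the best marginal gain by at most $\epsilon/k$. The standard analysis \cite{NWF78} shows that each round multiplies the distance to $\OPT(v)$ by at most $1-1/k$ and then adds at most $\epsilon/k$. The result thus has welfare at least $(1-1/e)\OPT(v)-\epsilon$. For $n\ge2$ we apply Theorem~\ref{thm:main}. A single agent can simply be asked to name an outcome.
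\end{proof}

For auctions, let $\LP(v)$ be the value of the \emph{configuration LP}. It is the maximum of $\sum_i\E[v_i(S_i)]$ over random bundles $S_1,\dots,S_n$ with $\sum_i\Pr[j\in S_i]\le1$ for every item $j$. A bound on its integrality gap gives a relaxation with only $m$ tests.

\begin{lemma}\label{lem:lp}
If $\LP(v)\le\alpha\cdot\OPT(v)$ for all $v\in V$, then there is an $(\alpha,0)$-relaxation with $m$ tests.
\end{lemma}
\begin{proof}
For an item $j$, let $t^j_i(o)=1$ if $o$ assigns $j$ to agent $i$, and $t^j_i(o)=0$ otherwise. Then $\OPT(t^j)=1$. Given a profile $x$, let $S_i$ be the bundle of agent $i$ in a draw from $x_i$ with probability $1/(1+\eta(x))$, and let it be empty otherwise. These bundles are feasible for the LP. Since $\LP(v)\le n$,
\[
\sum_i v_i(x_i)\le(1+\eta(x))\,\LP(v)\le\alpha\cdot\OPT(v)+n\cdot\eta(x).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:auctions}
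The following hold for combinatorial auctions.
\begin{enumerate}
\item With a fixed number $n$ of XOS bidders, the smallest constant equilibrium ratio is $\alpha_n=1/(1-(1-1/n)^n)$.
\item MPH-$k$ valuations have equilibrium ratio $k+1$.
\item Submodular valuations have equilibrium ratio $\alpha\in[1,n]$ if and only if, for every $\epsilon$, a deterministic protocol with polynomial communication finds an $(\alpha,\epsilon)$-approximation.
\end{enumerate}
\end{theorem}
\begin{proof}
It is known that $\LP(v)\le\alpha_n\OPT(v)$ for $n$ XOS bidders \cite{DS06,Fei09}, and that $\LP(v)\le(k+1)\OPT(v)$ for MPH-$k$ valuations \cite{FFIILS15}. Lemma~\ref{lem:lp} and Theorem~\ref{thm:ce} give the upper bounds in the first two parts. For fixed $n$, every protocol for XOS bidders with a constant ratio below $\alpha_n$ needs communication exponential in $m$, already for polynomially bounded integer valuations \cite{DNS10}. Theorem~\ref{thm:main} turns this into the lower bound in the first part. The third part is Theorem~\ref{thm:main} for the convex class of submodular valuations.
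\end{proof}

\appendix

\section{Proof that (d) Implies (b) in Theorem~\ref{thm:main}}\label{app:barrier}

The argument is that of Roughgarden \cite{Rou14}. It uses the following theorem of Lipton, Markakis, and Mehta \cite{LMM03}. Every $n$-player game with at most $2^\ell$ actions per player and payoffs in $[-P,P]$ has a $\zeta$-MNE in which each player mixes uniformly over a multiset of actions whose size is polynomial in $n$, $\ell$, and $P/\zeta$.

Take the mechanism from (d) for accuracy $\gamma=\epsilon/(2n)$. Given $v\in V$, let $s$ be a $\zeta$-MNE of the form above, and let $z$ be the lottery over outcomes that it induces. Let $a_i$ be $v_i(z)$ rounded up to a multiple of $\gamma/n$. The pair $(s,a)$ can be written with polynomially many bits.

Let $R_i$ consist of those $v'_i\in V_i$ for which $v'_i(z)\le a_i$ and no deviation of agent $i$ from $s$ gains more than $\zeta$ under $v'_i$. The product set $R=\prod_i R_i$ is determined by $(s,a)$ and contains $v$. For every $v'\in R$, the profile $s$ is a $\zeta$-MNE. By (d),
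\[
\OPT(v')\le\alpha\Bigl(\sum_i a_i+\gamma\Bigr)\le\alpha\bigl(\OPT(v)+2\gamma\bigr)\le\alpha\cdot\OPT(v)+\epsilon.
\]
These sets $R$ therefore form a system of $(\alpha,\epsilon)$-certificates of polynomial length. \qed

\end{document}
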